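# The mean square of automorphic $L$-functions over intervals shorter than $T^{2/3}$

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $L(s)$ be $\zeta^2(s)$, or the $L$-function of a holomorphic or Maass Hecke cusp form for the full modular group. By work of H. Iwaniec [9], A. Good [6] and M. Jutila [12], [13], the integral of $|L(\frac12+it)|^2$ over $[T,T+T^{2/3}]$ is $O(T^{2/3+\varepsilon})$. For somewhat shorter intervals this same bound has remained the best available. We show that a power of $T$ is saved for every length $T^\theta$ with $\theta<\frac23$. The three kinds of forms are covered by one argument, as asked for in Y. Motohashi's note [15]. The new device is a local large sieve inequality, in which Vinogradov's method is applied to points of which only pair statistics are known.

*2020 Mathematics Subject Classification:* 11M06, 11F66, 11L07.

## 1. Basic facts

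This section lists the known results to be used. The theorem is stated in the second section, and its main tool is proved in the third. The last three sections contain the application of that tool.

Let $\lambda(n)$ be either the divisor function or the normalized $n$-th Hecke eigenvalue of a fixed holomorphic or Maass cusp form for $\mathrm{PSL}(2,\mathbb Z)$. Put $L(s)=\sum\lambda(n)n^{-s}$ and $e(x)=\exp(2\pi ix)$. Implied constants may depend on the form and on an arbitrarily small $\varepsilon>0$. With $T$ large, $X\lesssim Y$ means $X\ll T^{C\varepsilon}Y$ for an absolute $C$, and $X\approx Y$ means $X\lesssim Y\lesssim X$.

The $\lambda(n)$ are real, and
$$
\sum_{n\le x}\lambda(n)^4\ll x^{1+\varepsilon}.\tag1
$$
For cusp forms this follows from the Rankin–Selberg theory of the symmetric square lift [5].

For $(h,k)=1$, $h\bar h\equiv1\bmod k$ and $F\in C_c^\infty(0,\infty)$, the Voronoi formula ([11, Chapter 1], [14]) reads
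$$
\sum_n\lambda(n)e\Big(-\frac{nh}k\Big)F(n)=\mathcal R+\frac1k\sum_\pm\sum_{m\ge1}\lambda(m)e\Big(\pm\frac{m\bar h}k\Big)\int F(z)\mathcal J_\pm\Big(\frac{4\pi\sqrt{mz}}k\Big)dz.\tag2
$$
Here $\mathcal R=0$ for cusp forms, and $\mathcal R=k^{-1}\int(\log z+2\gamma-2\log k)F(z)\,dz$ for the divisor function, with Euler's constant $\gamma$. For $x\ge1$ we have $\mathcal J_-(x)\ll e^{-x}$, while $\mathcal J_+(x)$ has an asymptotic expansion in the functions $e^{\pm ix}x^{-1/2-j}$, $j\ge0$.

For $T^{1/2}\le G\le T^{2/3}$, the approximate functional equation [10, Theorem 5.3] gives
$$
\int_T^{T+G}|L(\tfrac12+it)|^2dt\lesssim G+\max_{N\le T^{1+\varepsilon}}I(N),\qquad
I(N)=\int_{T-2G}^{T+2G}\Big|\sum_n\frac{\lambda(n)w(n/N)}{n^{1/2+it}}\Big|^2dt,\tag3
$$
with a fixed smooth $w$ supported in $[\frac12,2]$. The mean value theorem for Dirichlet polynomials gives
$$
I(N)\lesssim G+N.\tag4
$$

We shall use the double large sieve [2, Lemma 2.4]. If $x$ and $y$ run over finite families in $\mathbb R^r$ with $|x_i|\le X_i$, $|y_i|\le Y_i$, then
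$$
\Big|\sum_{x,y}a_xb_ye(x\cdot y)\Big|^2\ll_r\prod_{i\le r}(1+X_iY_i)\sum_{|x_i-x_i'|\le1/(2Y_i)}|a_xa_{x'}|\sum_{|y_i-y_i'|\le1/(2X_i)}|b_yb_{y'}|,\tag5
$$
the conditions being imposed for all $i$.

The norm of a matrix or an operator is its operator norm. Its square is at most the sum of the squared norms of the blocks in any block decomposition. With blocks of size one, this is the Hilbert–Schmidt bound.

## 2. The problem

Motohashi [15] called for a theory of mean values that treats Eisenstein series, holomorphic forms and Maass forms alike. The spectral decompositions he had in view were later obtained in [16] and by V. Blomer and G. Harcos [1]. As to estimates over short intervals, all methods have led to the same bound,
$$
\int_T^{T+G}|L(\tfrac12+it)|^2dt\ll T^\varepsilon\big(G+T^{2/3}\big).\tag6
$$
This is due to Iwaniec [9] for $\zeta^2$ and to Good [6] for holomorphic forms. Jutila gave a proof free of spectral theory [12], and a treatment that includes Maass forms [13].

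For $G=T^\theta$ with $\theta<\frac23$, the bound (6) allows the whole mass of an interval of length $T^{2/3}$ to lie in a subinterval of length $G$. To our knowledge this has been excluded only for rather small $\theta$, by means of pointwise bounds. For $\zeta^2$, Bourgain's exponent $\frac{13}{84}$ [3] and the mean square of $\zeta$ exclude it when $\theta<\frac5{14}$. For cusp forms, the sub-Weyl bound of [7] excludes it when $\theta<\frac1{87}$. The recent work [17] on $\frac13\le\theta\le\frac12$ does not go below $T^{2/3}$.

We exclude it in the full range.

**Theorem.** *There is an absolute constant $c>0$ such that, for $1\le G\le T^{2/3}$,*
$$
\int_T^{T+G}|L(\tfrac12+it)|^2dt\ll T^{2/3+\varepsilon}\Big(\frac G{T^{2/3}}\Big)^c.
$$
*In particular, for every $\theta<\frac23$ there is a $\theta'<\frac23$ such that*
$$
\int_T^{T+T^\theta}|\zeta(\tfrac12+it)|^4dt\ll T^{\theta'}.
$$

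Sections 4 and 5 are a version of Jutila's transformation method [11], [12], with spacing arguments that go back to Bombieri and Iwaniec [2] and Huxley and Watt [8]. By themselves they give only (6). The gain comes from Sections 3 and 6.

The closest work in spirit is that of de Faveri and Pandey [4] on higher moments of $\zeta$. They too find cancellation in the off-diagonal terms of the Halász–Montgomery method for sums with square-root phases. Their argument rests on the additive energy of a one-dimensional set of large values, and differs from ours.

## 3. An idea

Put $D=T^{2/3}/G$. In the main case, Jutila's method leads to a solution of the free Schrödinger equation, sampled on a plane set of density $D^{-3}$. We apply duality separately on each square of side $W$. The Gram matrix then has about $W^2D^{-3}$ rows, and off-diagonal entries of size $W^{-1/2}$. Trivial estimation keeps its norm bounded up to $W=D^2$, and this choice returns exactly the bound $T^{2/3}$. Any power saving in the off-diagonal part permits a larger $W$, and hence proves the theorem.

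We obtain such a saving by Vinogradov's method [19], adapted to arbitrary real points that do not cluster. Let $W$ be large, and put
$$
\kappa=10^5,\quad s=\kappa^4/400,\quad \rho=W^{-1/(2\kappa)},\quad \Delta=W^{-1/100},\quad \sigma=W^{-3/8}.\tag7
$$

**Lemma 1.** *Let $\nu$ be a measure on $[-1,1]$ with $\nu(I)\le|I|$ for all intervals of length $|I|\ge W^{-1/200}$. Put $S_j=\sum_{i\le s}(x_i^j-x_{s+i}^j)$. Then, for $H\ge1$, the set where*
$$
|S_j|\le HW^{j/\kappa-1}\qquad(1\le j\le\kappa)
$$
*has $\nu^{2s}$-measure $\ll H^\kappa W^{402-\kappa/2}$.*

*Proof.* For $r\le\kappa$ and $\theta_1\ge\dots\ge\theta_r>0$ put
$$
\mathcal M_n(\nu;\theta)=\int\prod_{j\le r}\max(0,1-\theta_j|S_j|)\,d\nu^{2n},
$$
where $S_j$ is now formed with $2n$ variables, and $\mathcal M_0=1$. The weight has a non-negative Fourier transform. Hence $\mathcal M_n$ is the integral of $|f|^{2n}$ against a non-negative function, where $f(\xi)=\int e(\xi_1x+\dots+\xi_rx^r)\,d\nu$. It follows that translating the weight cannot increase the integral. Thus, for any box $\mathcal B$ with sides $O(H/\theta_j)$,
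$$
\nu^{2n}\{(S_j)_{j\le r}\in\mathcal B\}\ll H^r\mathcal M_n(\nu;\theta).\tag8
$$

Let $0<\tau<1$. Suppose that $\theta_r\tau^r\ge1$, and that $\nu(I)\le|I|$ whenever $|I|\ge\tau^\kappa$. Cover $[-1,1]$ by $O(1/\tau)$ disjoint intervals $I=[x_0,x_0+\tau)$ with $|x_0|\le1$. Let $\nu_I$ be the image of $\tau^{-1}\nu|_I$ under $x\mapsto(x-x_0)/\tau$. We claim that
$$
\mathcal M_{n+\kappa^2}(\nu;\theta)\ll_n\tau^{1+2+\dots+r}\max_I\mathcal M_n\big(\nu_I;(\theta_j\tau^j)_j\big).\tag9
$$

Apply Hölder's inequality to the factor $|f|^{2n}$. The left side of (9) is then $\ll$ the same integral with $2n$ of the variables distributed according to $\tau^{-1}\nu|_I$, for a single $I$. Replace each variable $x$ by $x-x_0$. Since the $\theta_j$ do not increase, the binomial theorem shows that the new power sums are still $O(1/\theta_j)$. The variables in $I$ contribute $O(\tau^j)$ to the $j$-th of them. So the $j$-th power sum of the other $2\kappa^2$ variables is $O(\tau^j)$.

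These last conditions are stable under displacements of size $\tau^\kappa$. In bounding their measure we may therefore replace $\nu$ by Lebesgue measure on $[-3,3]$. The vector of power sums then has a bounded density, because
$$
\int_{-3}^3e(\xi_1x+\dots+\xi_rx^r)\,dx\ll(1+|\xi|)^{-1/r}
$$
by [18, Theorem 7.3], and the $2\kappa^2$-th power of this is integrable. Hence the measure is $\ll\tau^{1+\dots+r}$. With those $2\kappa^2$ variables fixed, we apply (8) to the variables in $I$. This proves (9).

Now take $\theta_j=W^{1-j/\kappa}$ and $\tau=W^{-1/\kappa^2}$, and apply (9) $\kappa^2/400$ times. Before the $i$-th application discard those $j$ for which $\theta_j\tau^{ij}<1$; this can only increase $\mathcal M$. The hypothesis on the measure persists, since $\frac1{400}+\frac1\kappa\le\frac1{200}$. The index $j$ contributes a factor $\tau^j$ at each step that it survives. The total saving is thus $W$ to the power at least
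$$
\sum_{j\le\kappa}\Big(\min\Big(\frac j{400},1-\frac j\kappa\Big)-\frac j{\kappa^2}\Big)\ge\frac\kappa2-402.
$$
An appeal to (8) ends the proof. $\square$

The next assertion is our main tool.

**Lemma 2.** *Let $\delta=1/(4s^2)$, and let $\eta_0>0$ be a sufficiently small absolute constant. Suppose that $|x_0|$ and $|y_0|$ lie between $W^{-\eta_0}$ and $W^{\eta_0}$. Let $P$ and $Q$ be finite families of points $p=(a,a')$ and $q=(b,b')$ in $[-\rho,\rho]\times[-\sigma,\sigma]$. Suppose that each family has at most $Z\Delta/\rho$ members with first coordinate in any given interval of length $\Delta$. Then the matrix with entries*
$$
e(\phi(p,q)),\qquad\phi(p,q)=\frac{W(y_0+a'-b')^2}{4(x_0+a-b)},
$$
*has norm $\ll ZW^{-\delta}$.*

Remark. The trivial bound is $O(Z)$. Nothing is assumed about the distribution of $a'$ and $b'$.

*Proof.* It is enough to prove that, for all coefficients of modulus at most one,
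$$
\mathcal S=Z^{-2}\Big|\sum_{p,q}c_pd_q\,e(\phi(p,q))\Big|\ll W^{-4\delta}.\tag{10}
$$
Indeed, the fourth power of the norm is at most
$$
\sum_{p_1,q_1}\Big|\sum_{p,q}e\big(\phi(p,q)-\phi(p,q_1)-\phi(p_1,q)\big)\Big|,
$$
which is then $\ll Z^4W^{-4\delta}$.

In the rest of the proof, $\preceq$ denotes an inequality up to a factor $O(W^{O(\eta_0)})$, with absolute constants. Put $\tilde a=a/(x_0+a)$ and $\tilde b=b/(x_0-b)$. Both are at most $\rho_1=2\rho/|x_0|$ in modulus, and
$$
\frac{x_0}{x_0+a-b}=\frac{(1-\tilde a)(1+\tilde b)}{1+\tilde a\tilde b}=\sum_{j\ge0}(-1)^j(1-\tilde a)\tilde a^j\,(1+\tilde b)\tilde b^j.
$$
The terms with $j>\kappa$ contribute $\preceq W\rho^{2\kappa+2}=\rho^2$ to $\phi$. They may be omitted, at the cost of $O(\rho)$ in $\mathcal S$.

Expand $(y_0+a'-b')^2$ into six monomials. Of these, one has degree $i=0$ in $(a',b')$, two have degree $i=1$, and three have degree $i=2$. The phase becomes an inner product in $\mathbb R^{6(\kappa+1)}$ of a vector depending on $p$ and a vector depending on $q$. In the coordinate belonging to $j$ and to a monomial of degree $i$, we can take $XY\preceq W^{1-3i/8-j/\kappa}$ in (5). Now
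$$
\sum_{j\ge0}\max(0,t-j/\kappa)\le t+\tfrac12\kappa t^2,\qquad 1+2\big(\tfrac58\big)^2+3\big(\tfrac14\big)^2=\tfrac{63}{32}.
$$
So the product in (5) is $\preceq W^{63\kappa/64+6}$.

Apply Hölder's inequality with exponent $s$, first in $q$ and then in the resulting $s$-tuple of $p$'s. Then (5) gives
$$
\mathcal S^{2s^2}\preceq W^{63\kappa/64+6}\,U_PU_Q.
$$
Here $Z^{2s}U_P$ counts the $2s$-tuples from $P$ that satisfy the proximity conditions in (5), and $U_Q$ is defined similarly.

We keep only the conditions coming from the monomial $y_0^2$. With $S_j$ formed from the numbers $\tilde a$, they say that
$$
|S_j-S_{j+1}|\preceq W^{-1}\rho^{-j}\qquad(0\le j\le\kappa).
$$
As $S_0=0$, we get $|S_j|\rho_1^{-j}\preceq W^{j/\kappa-1}$ for $1\le j\le\kappa$. The same holds for $\tilde b$, starting from $S_j+S_{j+1}$.

The map $a\mapsto\tilde a/\rho_1$ has derivative $\asymp1/\rho$ in modulus, and $\rho W^{-1/200}\ge\Delta$. Hence a constant multiple of $Z^{-1}$ times the counting measure of the points $\tilde a/\rho_1$ satisfies the hypothesis of Lemma 1, and likewise for $\tilde b/\rho_1$. Therefore $U_P,U_Q\preceq W^{402-\kappa/2}$, and
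$$
\mathcal S^{2s^2}\preceq W^{810-\kappa/64}\le W^{-700}.
$$
For small $\eta_0$ this implies (10). $\square$

## 4. Transformation

Until the proof of the theorem we assume that
$$
1\le D=T^{2/3}/G\le T^{1/30},\qquad G\le N\le T^{1+\varepsilon}.
$$
We put
$$
A=T/N,\qquad K=(G/A)^{1/2},\qquad M=T^{1+\varepsilon}/G.
$$
Thus $T^{-\varepsilon}\le A\le M$ and $K\ge T^{2/15}$.

Let $J$ run over the powers of $2$ in $[1,K]$. To each reduced fraction $h/k\in[A/30,A]$ with $K/(2J)<k\le K/J$ we attach the point
$$
(X,Y)=\Big(M\frac{\bar h}k,\ \Big(\frac{2MT}{\pi hk}\Big)^{1/2}\Big),\qquad0\le\bar h<k.\tag{11}
$$
Let $\mathcal P_J$ be the set of these points. Their ordinates all have the same order of magnitude, which is $\approx MJ$. Their number is $O(R)$, where
$$
R=A(K/J)^2=G/J^2.
$$

**Lemma 3.** *We have $I(N)\lesssim G+\max\mathcal I_J$, where*
$$
\mathcal I_J=\frac1M\sum_{(X,Y)\in\mathcal P_J}\int_{-\ell}^\ell|u(X,Y+y)|^2dy,\qquad\ell\approx J\Big(1+\frac{JM}G\Big).
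$$
*The maximum is taken over $J$ and over the functions*
$$
u(X,Y)=\sum_{m\le M}\beta_m\,e(\xi_m^2X\pm\xi_mY),\qquad\xi_m=\sqrt{m/M},\quad|\beta_m|\le|\lambda(m)|(M/m)^{1/4}.
$$

*Proof.* Let $\varphi$ be smooth, equal to $1$ on $[-3,3]$, and supported in $[-4,4]$. Put
$$
\Phi(x)=e(-x)\varphi\Big(\frac{2\pi x-T}G\Big),\qquad\tilde\Phi(t)=\int_0^\infty\Phi(x)x^{-1/2+it}dx.
$$
The first and second derivative tests give $\tilde\Phi(t)\ll1$ for all real $t$. Since $G\ge T^{19/30}$, stationary phase gives $|\tilde\Phi(t)|=1+o(1)$ for $|t-T|\le2G$. Plancherel's theorem for the Mellin transform now has two consequences. First,
$$
I(N)\ll\int_0^\infty|U(\alpha)|^2d\alpha,\qquad U(\alpha)=\sum_n\lambda(n)w(n/N)\Phi(n\alpha).
$$
Second, for every $V\in L^2(0,\infty)$,
$$
\int_0^\infty\Big|\int V(z)\Phi(z\alpha)\,dz\Big|^2d\alpha\ll\int|V(z)|^2dz.\tag{12}
$$

By Dirichlet's theorem, the support of $U$ is covered by the arcs $\alpha=h/k+\theta$, $|\theta|\le1/(kK)$, around the fractions considered above. On such an arc we apply (2) with
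$$
F(z)=w(z/N)\,\varphi\Big(\frac{2\pi z\alpha-T}G\Big)e(-\theta z).
$$
Its support has length $O(K^2)$, and $F^{(j)}\ll_j(kK)^{-j}$.

The term $\mathcal R$ is $\lesssim k^{-1}K^2(1+K^2|\theta|)^{-1}$. Its square integral, summed over all arcs, is $\lesssim AK^2=G$.

The arguments of $\mathcal J_\pm$ are $\gg\sqrt{mN}/K\ge\sqrt m\,T^{1/6}$. So $\mathcal J_-$ is negligible, and $\mathcal J_+$ may be replaced by a bounded number of terms of its expansion. Each integration by parts gains a factor $O(\sqrt{N/m}/K)$. As $M=T^\varepsilon N/K^2$, the terms with $m>M$ are negligible too.

Let $K/(2J)<k\le K/J$. Throughout the arc, $F$ is supported in the range
$$
z=\frac{Tk}{2\pi h}\Big(1+O\Big(\frac GT+\frac JG\Big)\Big).\tag{13}
$$
What remains of $U(\alpha)$ is therefore a sum of boundedly many integrals $\int V(z)\Phi(z\alpha)dz$. In each of them $V$ is independent of $\theta$, is supported in (13), and satisfies
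$$
|V(z)|^2\ll\frac1{k\sqrt{MN}}\,\big|u\big(M\bar h/k,\,2\sqrt{Mz}/k\big)\big|^2.
$$
The coefficients $\beta_m=\lambda(m)(M/m)^{1/4}m^{-j/2}$ of $u$ do not depend on the fraction. Apply (12), and substitute $Y+y=2\sqrt{Mz}/k$ with $Y$ as in (11). Then $dz\asymp k\sqrt{N/M}\,dy$, and (13) gives $|y|\le\ell$. Summing over the arcs proves the lemma. $\square$

Since $J\le K\lesssim\sqrt G\le M$ and $A\le M$, we have
$$
J\lesssim\ell\lesssim M,\qquad \frac{A\ell}{MJ}\approx\frac AM+\frac J{K^2}\lesssim1.\tag{14}
$$

## 5. Spacing

The following pair counts describe the distribution of $\mathcal P_J$.

**Lemma 4.** *Let $t,t'>0$.*

(a) *For each $(X,Y)\in\mathcal P_J$, there are $\lesssim1+At'/(MJ)$ points $(X,Y')\in\mathcal P_J$ with $|Y-Y'|\le t'$.*

(b) *The number of pairs in $\mathcal P_J$ with $0<|X-X'|\le t$ and $|Y-Y'|\le t'$ is $\lesssim R^2M^{-2}\,t\,(t+t'/J)$.*

*Proof.* The value of $X$ determines $k$ and $h\bmod k$. Consecutive admissible ordinates then differ by $\approx MJ/A$. This gives (a).

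For (b), complete the columns $(h,k)^t$ and $(h',k')^t$ to matrices $g,g'\in\mathrm{SL}(2,\mathbb Z)$ with lower right entries $\bar h,\bar h'$. Write $g'g^{-1}=\begin{pmatrix}a&b\\c&d\end{pmatrix}$. Then
$$
h'=ah+bk,\qquad k'=ch+dk,\qquad c=kk'(X-X')/M,
$$
so that $1\le|c|\le Rt/(AM)$. Also $d=k'/k-ch/k$ and $a=k/k'+ch'/k'$ are $\lesssim|c|A$, and $ad\equiv1\bmod c$. Hence there are $\lesssim|c|A^2$ matrices for each $c$.

Fix the matrix. With $r=h/k$ we have
$$
f(r):=(ar+b)(cr+d)-r=r\Big(\frac{h'k'}{hk}-1\Big)\lesssim\frac{At'}{MJ},\qquad f'(r)=2c(ar+b).
$$
At admissible $r$ we have $ar+b=h'/k\gg A$, and by linearity the same bound holds between them. So $r$ lies in an interval of length $\lesssim t'/(MJ|c|)$. This contains $\lesssim1+Rt'/(AMJ|c|)$ fractions with denominator at most $K/J$. Summation over the matrices gives (b). $\square$

**Lemma 5.** *For $H\ge M$ we have*
$$
\int_0^M\int_{-H}^H|u(X,Y)|^4\,dY\,dX\lesssim M^3H.\tag{15}
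$$
*Moreover,*
$$
\mathcal I_J\lesssim G/J+M+T^{2/3}D^{1/2}/J.\tag{16}
$$

*Proof.* By (1), both $\sum|\beta_m|^2$ and $\sum|\beta_m|^4$ are $\lesssim M$. Let $\mathcal N(H,H')$ be the sum of $|\beta_{m_1}\beta_{m_2}\beta_{m_3}\beta_{m_4}|$ over the quadruples with
$$
m_1-m_2=m_3-m_4=j,\qquad0<|j|\le H',\qquad|\xi_{m_1}-\xi_{m_2}-\xi_{m_3}+\xi_{m_4}|\le1/H.
$$
With $i=m_3-m_1$, the last absolute value equals
$$
\frac{|j|}{\sqrt M}\Big|\frac1{\sqrt{m_1}+\sqrt{m_2}}-\frac1{\sqrt{m_3}+\sqrt{m_4}}\Big|\ge\frac{|ij|}{4M^2}.
$$
There are thus $\lesssim H'+M^2/H$ admissible pairs $(i,j)$. By Hölder's inequality each contributes $\lesssim M$. Hence
$$
\mathcal N(H,H')\lesssim M(H'+M^2/H).
$$

Majorize the characteristic function of $[-H,H]$ by a function whose Fourier transform is supported in $[-1/H,1/H]$. The left side of (15) is then $\lesssim MH(M^2+\mathcal N(H,M))$, as required.

For (16), majorize the characteristic function of $[-\ell,\ell]$ in the same way and expand $|u|^2$. Only pairs with $|\xi_m-\xi_{m'}|\le1/\ell$ remain, and for them $|m-m'|\le2M/\ell$. The diagonal contributes $\lesssim\ell R$ to $\mathcal I_J$.

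To the other terms apply (5), with the points of $\mathcal P_J$ on one side and the vectors $(\xi_m^2-\xi_{m'}^2,\pm(\xi_m-\xi_{m'}))$ on the other. By the bound for $\mathcal N$, Lemma 4 and (14), they contribute
$$
\lesssim\frac\ell M\Big(\frac M\ell\cdot\frac{MJ}\ell\cdot\frac{M^2}J\cdot\Big(R+\frac{R^2\ell^2}{M^2}\Big)\Big)^{1/2}\ll M\sqrt R+\ell R.
$$
Finally, $\ell R\approx G/J+M$ and $M\sqrt R\approx T^{2/3}D^{1/2}/J$. $\square$

With $D=1$, the estimates (3), (4), (16) and Lemma 3 give (6) for $G\le T^{2/3}$.

## 6. Localization

For small $J$ we must do better than (16). We fix $\varepsilon_0>0$, assume that $D\ge T^{\varepsilon_0}$, and take $\varepsilon$ small in terms of $\varepsilon_0$. Every fixed positive power of $D$ occurring below then dominates the factors hidden in $\lesssim$. Put $\eta=\min(\eta_0,\delta/5)$.

**Lemma 6.** *If $J\le D^{11/20}$ and $N\ge T^{2/3}D^{-1/100}$, then $\mathcal I_J\lesssim T^{2/3}D^{-\eta/2}$.*

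*Proof.* Here $\ell\approx J$. Put
$$
E=D^{\eta/2},\qquad W=D^2JE,\qquad\Pi=R^2W^2/M^2,
$$
and retain the notation (7). We have
$$
D^2\le W\le D^{2.56},\qquad W^3\le M,\qquad\frac\Pi R\approx DE^2,\qquad\frac{AW}{MJ}\approx DE\,\frac{T^{2/3}}N.\tag{17}
$$

Tile the plane by squares of side $W$, and let $B$ run over those that meet $\mathcal P_J$. There are $\lesssim M^2J/W^2$ of them. By Lemma 4(b), there are $\lesssim\Pi$ pairs of points with $X\ne X'$ that lie in a common square.

*Duality on a square.* Let $\psi\ge0$ be smooth, equal to $1$ on $[-2,2]$, and supported in $[-3,3]$. Put
$$
\mathcal K(X,Y)=\int\psi(\xi)e(\xi^2X+\xi Y)\,d\xi.
$$
Integration by parts and stationary phase give
$$
\mathcal K(X,Y)\ll(1+|X|)^{-1/2}\Big(1+\frac{|Y|}{1+|X|}\Big)^{-2},\tag{18}
$$
$$
\mathcal K(X,Y)=\frac{e(\frac18\operatorname{sgn}X)}{|2X|^{1/2}}\,\psi\Big(-\frac Y{2X}\Big)e\Big(-\frac{Y^2}{4X}\Big)+O(|X|^{-3/2})\qquad(|X|\ge1).\tag{19}
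$$

Let $\mu_B$ be the sum of the length measures on the segments $p+\{0\}\times[-\ell,\ell]$, for $p\in\mathcal P_J\cap B$. Let $\mathcal K_B$ be the operator on $L^2(\mu_B)$ with kernel $\mathcal K(p-p')$. By duality, any $f$ supported in $[-2,2]$ satisfies
$$
\int\Big|\int f(\xi)e(\xi^2X+\xi Y)\,d\xi\Big|^2d\mu_B\le\|\mathcal K_B\|\,\|f\|_2^2.
$$

Let $\chi_B$ be a translate and $W$-dilate of a fixed Schwartz function, chosen so that $|\chi_B|\ge1$ on the support of $\mu_B$ and $\hat\chi_B$ is supported in a disc of radius $O(1/W)$ about the origin. The Fourier transform of $u\chi_B$ is supported on the parabolas $(\xi^2+v,\xi)$ with $|\xi|\le2$ and $v\ll1/W$. Apply Cauchy's inequality in $v$, then the last display on each parabola, then Plancherel's theorem. We get
$$
\int|u|^2d\mu_B\ll W^{-1}\|\mathcal K_B\|\,\|u\chi_B\|_2^2.
$$
By Cauchy's inequality, (15), the periodicity of $u$ in $X$ and the decay of $\chi_B$,
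$$
\sum_B\|u\chi_B\|_2^4\ll W^2\iint|u|^4\sum_B|\chi_B|^2\lesssim W^2M^4J.
$$
Hence $\mathcal I_J\lesssim MJ^{1/2}\big(\sum_B\|\mathcal K_B\|^2\big)^{1/2}$. We shall prove that
$$
\sum_B\|\mathcal K_B\|^2\lesssim M^2J/W^2+J^2\,\Pi\,W^{-1-\eta}.\tag{20}
$$
This suffices, for it gives
$$
\mathcal I_J\lesssim\frac{M^2J}W+J^{3/2}RW^{(1-\eta)/2}\approx T^{2/3}\big(E^{-1}+E^{1/2}W^{-\eta/2}\big)\ll T^{2/3}D^{-\eta/2}.
$$

*Near pairs.* We regard $\mathcal K_B$ as acting on the direct sum of the spaces $L^2[-\ell,\ell]$, one for each point of $\mathcal P_J\cap B$. Cut the $X$-range of $B$ into *slots* of length $\rho W$, the last possibly shorter. Call a pair of points *far* if their slots are at distance at least $W^{1-\eta}$. All other pairs have $|X-X'|\le3W^{1-\eta}$.

By Lemma 4(a) and (14), the segments on any one line $X=\text{const}$ overlap $\lesssim1$ times. So, by (18), the part of $\mathcal K_B$ coming from pairs with $X=X'$ has norm $\lesssim1$. This accounts for the first term in (20).

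For the other pairs that are not far we use the Hilbert–Schmidt bound. Classify them by the power of two $t\asymp1+|X-X'|$, and by the least $i\ge0$ with $|Y-Y'|\le2\ell+2^it$. By Lemma 4(b), a class has $\lesssim2^iR^2t^2/M^2$ members. By (18), each member contributes $\ll\ell^2t^{-1}2^{-4i}$. As $t\ll W^{1-\eta}$, the total is $\lesssim J^2\Pi W^{-1-\eta}$.

*Far pairs.* For $|y|\le2\ell$, let $F_B(y)$ be the matrix indexed by $\mathcal P_J\cap B$ whose entry is $\mathcal K(X-X',Y-Y'+y)$ at far pairs and $0$ elsewhere. The remaining part of $\mathcal K_B$ has squared norm at most $\int_{-\ell}^\ell\int_{-\ell}^\ell\|F_B(y-y')\|^2dy\,dy'$. It is therefore enough to show that, for each fixed $y$,
$$
\sum_B\|F_B(y)\|^2\lesssim\Pi\,W^{-1-\eta}.\tag{21}
$$

We shall divide the points of each square into *groups*, each lying in one slot and having diameter $O(\rho W)$. This decomposes $F_B(y)$ into blocks. On each far block we use (19), and replace the factor in front of $e(-Y^2/4X)$ by its value at one entry of the block. The error in each entry is $O(\rho W^{-1/2+2\eta})$. By the Hilbert–Schmidt bound, these errors contribute $\lesssim\Pi\rho^2W^{-1+4\eta}$ to (21), which is admissible.

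The frozen factor is $O(W^{(\eta-1)/2})$. Thus it remains to prove that
$$
\sum_{\text{blocks}}\Big\|\Big(e\Big(-\frac{(Y-Y'+y)^2}{4(X-X')}\Big)\Big)\Big\|^2\lesssim\Pi\,W^{-2\eta},\tag{22}
$$
the sum being over the far blocks, in all squares, whose frozen factor is not zero. The choice of groups depends on $N$.

*Case 1: $N\ge T^{2/3}/\Delta$.* By (17),
$$
\frac{AW}{MJ}\lesssim\Delta\,\frac\Pi R,\qquad1\lesssim\sigma\Delta\,\frac\Pi R,\tag{23}
$$
the latter because $\sigma\Delta=W^{-0.385}\ge D^{-1}$. Let $n_B$ be the number of points in $B$. Lemma 4 and (23) give $\sum_Bn_B^2\lesssim\Pi$.

Let $\vartheta\in[7,8]$. Cut the plane into the strips $j\sigma W\le Y-\vartheta X<(j+1)\sigma W$, and cut each slot into intervals of length $\Delta W$, the last possibly shorter. This divides each square into *cells*. We claim that, for a suitable $\vartheta$,
$$
\sum_{\text{cells }C}\#(\mathcal P_J\cap C)^2\lesssim\Pi\,\sigma\Delta.\tag{24}
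$$

Pairs with $X=X'$ contribute $\lesssim R(1+\sigma AW/(MJ))$, which is admissible by (23). Pairs with $0<|X-X'|\le\sigma W$ contribute $\lesssim\Pi\sigma^2$, by Lemma 4(b). A pair with $|X-X'|\asymp t$, where $\sigma W\le t\le\Delta W$, can share a cell only if $Y-Y'\ll t$. It then does so for a set of $\vartheta$ of measure $O(\sigma W/t)$. On average over $\vartheta$, such pairs contribute $\lesssim R^2M^{-2}t\sigma W\le\Pi\sigma\Delta$. Summing over dyadic $t$ proves (24).

Call a cell of $B$ *heavy* if it contains more than $W^{4\eta}\sigma\Delta\,n_B$ points. There are at most $(W^{4\eta}\sigma\Delta)^{-1}$ heavy cells in $B$. Let $n_B^*$ be the number of points in them. Cauchy's inequality and (24) give $\sum_B(n_B^*)^2\lesssim\Pi W^{-4\eta}$, and hence
$$
\sum_Bn_Bn_B^*\lesssim\Pi\,W^{-2\eta}.
$$
The entries of $F_B(y)$ are $O(W^{(\eta-1)/2})$. So the rows and columns of these points contribute admissibly to (21), and we delete them.

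A group now consists of the remaining points in one slot and one strip. There are $O(1/(\rho\sigma))$ groups in $B$. Consider a block in (22). Let $(X_0,Y_0)$ be the value of $(X-X',Y-Y'+y)$ at the entry where the factor was frozen. That factor is not zero, so $|Y_0|\le6|X_0|$. Put $x_0=X_0/W$ and $y_0=(Y_0-\vartheta X_0)/W$. Then
$$
W^{-\eta}\le|x_0|\le|y_0|\le14.
$$

In each of the two groups use the coordinates $(X/W,(Y-\vartheta X)/W)$, measured from the point belonging to that entry. In the identity
$$
\frac{Y^2}X=\frac{(Y-\vartheta X)^2}X+2\vartheta Y-\vartheta^2X,
$$
the linear terms only multiply rows and columns by numbers of modulus one. Up to such factors and complex conjugation, the block is thus a matrix of the kind in Lemma 2, with $Z\asymp W^{4\eta}\rho\sigma\,n_B$. The left side of (22) is therefore
$$
\ll\sum_BW^{8\eta-2\delta}n_B^2\lesssim\Pi\,W^{-2\eta}.
$$

*Case 2: $T^{2/3}\Delta\le N<T^{2/3}/\Delta$.* Now the points of a square may occupy too few lines $X=\text{const}$ for Lemma 2 to apply. On each line, however, they are very nearly in arithmetic progression. We take as groups the points of $B$ on one such line with $Y$ in one of $O(1/\rho)$ intervals of length $\rho W$.

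Along a line we have $h=h_0+bk$ with $b\in\mathbb Z$. Treating $b$ as a real variable, we find from (11) that
$$
\frac{dY}{db}=-g_k(Y),\qquad g_k(Y)=\frac{\pi k^2Y^3}{4MT}.
$$
All these values have one order of magnitude, say $g$, and $g\approx MJ/A$. By (17), $W/g\gtrsim D\Delta\ge W^{0.38}$ and $g\gtrsim DJ\Delta$.

Let $Y_B$ be the ordinate of the lower edge of $B$. The ordinates in a group have the form
$$
Y^*-g_k(Y_B)\,b+O(W^2/Y_B),\qquad0\le b\le n,
$$
where $n\asymp\rho W/g$, so that $n\ge W^{1/3}$. The error term is $\lesssim1/W$. It changes the phase in (22) by $\lesssim W^{\eta-1}$, and may be dropped by the Hilbert–Schmidt bound. Up to factors of modulus one on rows and columns, a block is then a submatrix of
$$
\big(e(\omega bb')\big)_{0\le b,b'\le n},\qquad\omega=\frac{g_k(Y_B)g_{k'}(Y_B)}{2(X-X')}.
$$

Choose a reduced fraction $a/q$ with $q\le W^{1/4}$ and $|\omega-a/q|\le1/(qW^{1/4})$. Write $\langle x\rangle$ for the distance from $x$ to the nearest integer. The squared norm of the block is
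$$
\ll\sum_{|b|\le n}\min\big(n,\langle\omega b\rangle^{-1}\big)\ll(n/q+1)(n+q\log q)\lesssim n^2/q.
$$
Call $\omega$ exceptional if $q\le W^{1/10}$.

Fix the two lines, and put $\Omega=g^2/|X-X'|$. Then $|\omega|\asymp\Omega$ and $W^{-0.03}\le\Omega\le W^{1+\eta}$. The exceptional $\omega$ of this size lie in $O((1+\Omega)W^{1/5})$ intervals, of total length $O((1+\Omega)W^{-3/20})$.

On the other hand, $Y_B$ runs in steps of $W$ through $O(H)$ values, where $H\asymp Y_B/W\approx MJ/W\ge W^2$. Since $\omega$ is proportional to $Y_B^6$, it moves monotonically in steps $\asymp\Omega/H$. The number of squares with exceptional $\omega$ is therefore
$$
\ll(1+\Omega)W^{1/5}+H(1+\Omega^{-1})W^{-3/20}\ll HW^{-1/10}.
$$
So the two lines contribute $\lesssim H\rho^{-2}n^2W^{-1/10}$ to (22).

By the spacing of the fractions $\bar h/k$, there are $\ll(K/J)^4W/M=R^2W/(A^2M)$ pairs of lines with $0<|X-X'|\le W$. Hence the left side of (22) is
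$$
\lesssim\frac{R^2W}{A^2M}\cdot\frac{MJ}W\cdot\Big(\frac{AW}{MJ}\Big)^2W^{-1/10}\le\Pi\,W^{-1/10}.
$$

As $D^{-1/100}\ge\Delta$, the two cases cover all $N$ in the lemma. This proves (21), and so (20). $\square$

*Proof of the theorem.* Let first $T^{\varepsilon_0}\le D\le T^{1/30}$. If $N\le T^{2/3}D^{-1/100}$, we use (4). Otherwise we use Lemma 3. For $J>D^{11/20}$, the bound (16) gives $\mathcal I_J\lesssim T^{2/3}D^{-1/20}$. For the other $J$ we have Lemma 6. By (3),
$$
\int_T^{T+G}|L(\tfrac12+it)|^2dt\lesssim T^{2/3}D^{-\eta/2}.
$$

If $T^{1/30}<D\le T^{2/3}$, we enlarge the interval to length $T^{19/30}$. This gives the bound $T^{2/3-\eta/60}\le T^{2/3}D^{-\eta/40}$, up to a factor $T^{O(\varepsilon)}$. If $D<T^{\varepsilon_0}$, the assertion follows from (6) with a loss of at most $T^{\varepsilon_0}$. Since $\varepsilon_0$ is arbitrary, the theorem holds with $c=\eta/40$. $\square$

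**Concluding remark.** The constant $c$ is effective but extremely small, and we have not tried to optimize it. The Lindelöf hypothesis would give $c=1$. In particular, we do not prove the bound $GT^\varepsilon$ for any $G=T^\theta$ with $\theta<\frac23$.

Nor do we improve the bound $O(T^{2/3+\varepsilon})$ for the error term $E_2(T)$ in the fourth moment of $\zeta$, or for its analogue for cusp forms. The theorem does show that, for $\theta<\frac23$, the increment $E_2(T+T^\theta)-E_2(T)$ is smaller than $T^{2/3}$ by a power of $T$. To lower the exponent for $E_2(T)$ itself, one would need an asymptotic formula when $D$ is close to $1$. There the set $\mathcal P_1$ is no longer sparse, and our argument gives nothing.
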